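\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ReT}{Re}
\DeclareMathOperator{\osc}{osc}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}

\title[]{Global well-posedness of the Zakharov system with white noise dispersion in dimensions up to three}
\author{Claude}
\date{Autonomous unpublished manuscript}

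\begin{document}

\begin{abstract}
We study the Zakharov system on $\R^d$, $d\le 3$, when the dispersion coefficient of the Schr\"odinger equation is perturbed by a white noise in time.
We prove that a noise of any positive intensity rules out Langmuir collapse: every initial value in the energy space generates a unique solution, and this solution is almost surely global.
We also prove that the solution map extends continuously to $L^2\times H^{-1/2}$, the critical space in dimension three, and that higher regularity persists.
The only conservation law used is that of the $L^2$-norm of the Schr\"odinger component.
\end{abstract}

\maketitle
{\small\noindent
{\bf AMS Classification.} 60H15. 60H50. 35Q55. 35R60. 35B44.

\bigskip\noindent{\bf Keywords.} Stochastic partial differential equations. Zakharov system. White noise dispersion. Regularization by noise. Langmuir collapse. Global well-posedness. Critical regularity.}

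\section{Introduction}\label{intro}

We are interested in the Cauchy problem for the Zakharov system with white noise dispersion
\begin{align}\label{prob}
\begin{split}
\ii\,\dd u+\kappa\Delta u\,\dd t+\eps\Delta u\circ\dd\beta(t)&=nu\,\dd t,\\
\partial_t^2n-\Delta n&=\Delta|u|^2,
\end{split}
\end{align}
posed on $\R^d$ with $d\in\{1,2,3\}$. Here $u$ is complex-valued, $n$ is real-valued, $\beta$ is a standard real Brownian motion, and $\circ$ is the Stratonovich product. The parameter $\kappa\in\R$ is the mean dispersion and $\eps>0$ is the intensity of the noise. For $\kappa=1$ and $\eps=0$, this is the model introduced in \cite{Za} for the envelope $u$ of the electric field and the fluctuation $n$ of the ion density in a plasma. As usual, we work with the unknown $N=n-\ii|\nabla|^{-1}\partial_tn$, for which the energy space is $(u,N)\in H^1\times L^2$. The noise preserves the $L^2$-norm of $u$, but it destroys the conservation of energy.

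The deterministic system is locally well-posed in the energy space \cite{BC,GTV}, and in a large range of Sobolev spaces, see \cite{Sa}. The space $L^2\times H^{-1/2}$ has a special role. In this space, the problem is globally well-posed for $d=1$ \cite{CHT} and locally well-posed for $d=2$ \cite{BHHT}. For $d=3$ it is the critical space in the sense of \cite{GTV}, and the local theory of \cite{BH} comes arbitrarily close to it. In dimensions two and three, solutions may blow up in finite time, a phenomenon known as Langmuir collapse. Blow-up solutions were constructed in \cite{GM} for $d=2$, and recently in the preprint \cite{Yin} for $d=3$. According to the preprint \cite{Liu}, every radial solution with negative energy blows up in finite time in both dimensions.

It is natural to ask whether a random perturbation can remove the collapse, and several partial answers are available. In dimension one, where there is no collapse, global solutions with additive noise are obtained in \cite{Ts}. The work \cite{HRSZ3} treats the three dimensional system with a linear multiplicative noise in the Schr\"odinger equation. When this noise conserves the $L^2$-norm, the solution is shown to exist as long as it stays below the ground state. For a noise which does not conserve the $L^2$-norm, the probability of blow-up before a given time is shown to tend to zero as the intensity tends to infinity. The effect of such strong non-conservative noises on global existence and scattering in dimensions $d\ge4$ is studied in \cite{HRSZ4,SZZ}. We are not aware of any result in dimension two or three which excludes collapse with probability one, or which excludes it for large data by means of a weak or conservative noise.

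White noise dispersion originates in fibre optics, see \cite{Ma}. For the nonlinear Schr\"odinger equation, it leads to global solutions for $L^2$-subcritical powers \cite{dBD} and for the critical quintic power in dimension one \cite{DT}. Pathwise theories for equations with modulated dispersion are developed in \cite{CG,CGLLO}. These results do not apply to \eqref{prob}. The wave equation loses a derivative, and in dimension three the formal subsonic limit of \eqref{prob} is the cubic Schr\"odinger equation, which is $L^2$-supercritical.

Our main result, Theorem~\ref{th-main}, states that for every $\eps>0$ the system \eqref{prob} is globally well-posed. For each initial value in $H^1\times L^2$, with no condition of size or symmetry, there is a unique solution, and almost surely it exists for all times. The solution map extends continuously to $L^2\times H^{-1/2}$, and one has almost surely
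\[
\norm{u(t)}_{L^2}=\norm{u_0}_{L^2},\qquad \sup_{t\ge0}\ \e^{-C\eps^{-2}\norm{u_0}_{L^2}^2t}\norm{N(t)}_{H^{-1/2}}<\infty .
\]
Smooth initial values give smooth solutions, see Corollary~\ref{cor-smooth}. In particular, the blow-up described in \cite{GM,Yin,Liu} is removed by an arbitrarily weak conservative noise. Note that our noise is not the one used in \cite{HRSZ3,HRSZ4,SZZ}, and that we make no claim about the models of those works.

The global argument follows the scheme of Colliander, Holmer and Tzirakis \cite{CHT}. We show that when $N$ has size $R$ in $H^{-1/2}$, its nonlinear increment over a time $\delta\sim R^{-2}$ is of order $\delta^{1/2}$, with a constant depending only on $\eps$ and on the conserved $L^2$-norm. The growth of $N$ is then at most exponential. There is no room for a loss in these exponents, and the exponent $1/2$ is exactly the one for which Young integration, as used in \cite{CG}, fails. What saves the argument is that the size $\delta^{1/2}$ is attained only on few time intervals: the same quantity, conditioned on a more distant past, is smaller. Lemma~\ref{lem-bil} quantifies this gain, and Lemma~\ref{lem-sew} uses it to estimate the nonlinear terms without logarithmic loss. The latter lemma is of sewing type \cite{Gu,Le}. It combines a conditioning at earlier times, as in \cite{Ge,MP}, with Besov norms in time, as in \cite{FS}, and with a decomposition into step functions, as in \cite{HHK}. Finally, we use approximations which conserve the $L^2$-norm exactly and control their higher norms by estimates which are linear in those norms, as was done in \cite{BrCo} for a Hartree nonlinearity.

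The paper is organized as follows. Section~\ref{sec-not} contains the notation and the bilinear estimates for arguments which do not depend on time. These estimates are extended to adapted processes in Section~\ref{sec-int}. In Section~\ref{sec-cauchy}, we introduce a regularized system, bound its solutions, and state the main theorem and its corollaries. The theorem is proved in Section~\ref{sec-proof}.

In what follows, the value of the constant $C$ may change at each occurrence, and it never depends on $\kappa$ or on the cut-off parameter $\lambda$ introduced below. Initial values are deterministic. We assume that $\eps\in(0,1]$. For $\eps>1$, all the proofs hold with $\eps$ replaced by $1$ in the bounds.

\section{Setting and preliminary results}\label{sec-not}

Let $\widehat f$ be the unitary Fourier transform of $f$ and let $\jb{\xi}=(1+|\xi|^2)^{1/2}$. For $k\in\R$, the Sobolev space $H^k=H^k(\R^d,\C)$ has the norm $\norm{f}_{H^k}=\|\jb{\xi}^k\widehat f\|_{L^2}$ and is regarded as a real Hilbert space. We set $X^{k,l}=H^k\times H^l$. A pair $(k,l)$ is called \emph{admissible} if one of the following conditions holds:
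\begin{enumerate}
\item[(A1)] $l\ge-\frac12$ and $k=l+\frac12$;
\item[(A2)] $l\ge0$ and $l+\frac12<k\le l+1$.
\end{enumerate}
The \emph{reference space} of $X=X^{k,l}$ is $Z=X^{0,-1/2}$ in case (A1), and $Z=X^{1/2,0}$ in case (A2). In both cases $\norm{\cdot}_Z\le\norm{\cdot}_X$, and $Z$ is itself of type (A1). The energy space $X^{1,0}$ is of type (A2). If $(k,l)$ is admissible, then so is $(k+\theta,l+\theta)$ for all $\theta\ge0$.

The process $\beta$ is a Brownian motion with respect to a complete right-continuous filtration $(\cF_t)_{t\ge0}$, and $\E_r$ stands for $\E[\,\cdot\,|\cF_r]$. Set
\[
W(t)=\kappa t+\eps\beta(t),\qquad S(t)=\e^{\ii W(t)\Delta},\qquad U(t)=\e^{\ii t|\nabla|}.
\]
The operators $S(t)$ and $U(t)$ are isometries of every space $H^k$. In terms of $N$, the system \eqref{prob} reads
\[
\ii\,\dd u+\Delta u\circ\dd W=\ReT(N)u\,\dd t,\qquad \ii\partial_tN+|\nabla|N=-|\nabla||u|^2 .
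\]
As in \cite{dBD}, it is understood in the mild sense. To write it in this form, introduce the unknown
\[
z(t)=(v(t),M(t))=\bigl(S(t)^{-1}u(t),U(t)^{-1}N(t)\bigr),
\]
which has the same norms as $(u(t),N(t))$, and the real bilinear maps
\[
F_t(M,g)=-\ii S(t)^{-1}\bigl(\ReT(U(t)M)\,S(t)g\bigr),\qquad
G_t(f,g)=\ii U(t)^{-1}|\nabla|\bigl(S(t)f\,\overline{S(t)g}\bigr).
\]
For $x=(f,M)$ and $y=(g,M')$, let $B_t(x,y)=(F_t(M,g),G_t(f,g))$. Since $d\le3$, one has $H^1\subset L^6$ and $L^{3/2}\subset H^{-1/2}$. Therefore
\begin{equation}\label{crude}
\norm{B_t(x,y)}_{X^{-1/2,-1/2}}\le C\norm{x}_{X^{1,0}}\norm{y}_{X^{1,0}}.
\end{equation}
Given a stopping time $\tau$, we write $z^\tau(t)=z(t\wedge\tau)$. We say that $(u,N)$ is a \emph{mild solution} of \eqref{prob} up to time $\tau$ if $z^\tau$ is adapted with continuous paths in $X^{1,0}$, and if almost surely, for all finite $t\le\tau$,
\begin{equation}\label{mild}
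z(t)=z_0+\int_0^tB_\sigma(z(\sigma),z(\sigma))\,\dd\sigma\quad\text{in }X^{-1/2,-1/2},\qquad z_0=(u_0,N_0).
\end{equation}

For $\lambda\ge1$, let $\Pi_\lambda$ be the Fourier multiplier whose symbol is the indicator function of the ball of radius $\lambda$, and set
\[
B_t^\lambda(x,y)=\bigl(F_t(\Pi_\lambda M,g),\Pi_\lambda G_t(f,g)\bigr).
\]
The maps $B_t^\lambda$ satisfy \eqref{crude} uniformly in $\lambda$, and $B^\lambda_t(x,y)\to B_t(x,y)$ in $X^{-1/2,-1/2}$ as $\lambda\to\infty$, for $x,y\in X^{1,0}$.

Our first lemma is a version of the classical $L^2$ bound for the convolution of two densities carried by spheres. Much more general estimates of this kind are given in \cite{BH}. We use the shells $A_j=\{\xi\in\R^d:j\le|\xi|^2<j+1\}$, $j\in\Z$, which are empty for $j<0$.

\begin{lemma}\label{lem-shell}
Let $d\le3$. There exists $C\in(0,\infty)$ such that for all $q\in\Z$ and all nonnegative $\varphi,\psi,\chi\in L^2$, one has
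\[
\iint_{q\le|\xi|^2-|\xi'|^2<q+1}\varphi(\xi)\psi(\xi')\jb{\xi-\xi'}^{\frac12}\chi(\xi-\xi')\,\dd\xi\,\dd\xi'\le C\norm{\varphi}_{L^2}\norm{\psi}_{L^2}\norm{\chi}_{L^2}.
\]
\end{lemma}

\begin{proof}
Set $\eta=\xi-\xi'$. The region $|\eta|\le1$ is handled by Young's inequality, since the $L^1$-norm of $\chi$ on the unit ball is at most $C\norm{\chi}_{L^2}$.

Let $|\eta|>1$ and $j,j'\ge0$. We claim that the set of points $\xi'\in A_{j'}$ such that $\xi'+\eta\in A_j$ has measure at most $\pi/|\eta|$. Write $\xi'=\alpha\eta/|\eta|+\xi^\perp$, with $\xi^\perp\perp\eta$. The quantity $|\xi'+\eta|^2-|\xi'|^2=2\alpha|\eta|+|\eta|^2$ lies in an interval of length $2$, so $\alpha$ lies in an interval of length $1/|\eta|$. This proves the claim for $d=1$. For $d=2,3$ and fixed $\alpha$, the number $|\xi^\perp|^2$ lies in an interval of length $1$. This confines $\xi^\perp$ to a subset of $\R^{d-1}$ of measure at most $\pi$, and the claim follows.

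By the Cauchy--Schwarz inequality and the claim, the contribution of the region $\xi\in A_j$, $\xi'\in A_{j'}$, $|\eta|>1$ is at most
\[
\norm{\varphi}_{L^2(A_j)}\norm{\psi}_{L^2(A_{j'})}\Bigl(\int_{|\eta|>1}\frac{\pi\jb{\eta}}{|\eta|}\chi(\eta)^2\,\dd\eta\Bigr)^{\frac12}
\le C\norm{\varphi}_{L^2(A_j)}\norm{\psi}_{L^2(A_{j'})}\norm{\chi}_{L^2}.
\]
Only the indices $j\in\{j'+q,j'+q+1\}$ contribute. Summing over $j'$ with the Cauchy--Schwarz inequality gives the result.
\end{proof}

We next describe the effect of the noise on the nonlinear terms. Let $Z,X,Y$ be separable real Hilbert spaces. Consider maps $b_t(x,y)=\mathfrak b(t,W(t),x,y)$, where $\mathfrak b\colon[0,\infty)\times\R\times Z\times X\to Y$ is continuous, is bilinear in $(x,y)$, and is bounded by a constant times $\norm{x}_Z\norm{y}_X$. We say that $b$ is \emph{$K$-regularizing} from $Z\times X$ to $Y$ if, for all $0\le r\le s\le t\le r+1$ and all $\cF_r$-measurable $x,y$, one has
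\begin{equation}\label{reg}
\E_r\Bigl[\Bigl\|\int_s^tb_\sigma(x,y)\,\dd\sigma\Bigr\|_Y^2\Bigr]\le K^2\norm{x}_Z^2\norm{y}_X^2\,(t-s)^{\frac12}\int_s^t\frac{\dd\sigma}{\sqrt{\sigma-r}}.
\end{equation}
The right-hand side is of order $t-s$ when $r=s$, and it is smaller when $s-r$ is large compared with $t-s$.

\begin{lemma}\label{lem-bil}
Let $(k,l)$ be admissible, let $X=X^{k,l}$ and let $Z$ be its reference space. There exists $C\in(0,\infty)$, depending only on $d,k,l$, such that the following holds for all $\lambda\ge1$, with $K=C/\eps$.

One can write $B^\lambda_t(x,y)=b_t(x,y)+b'_t(y,x)$, where $b$ and $b'$ are $K$-regularizing from $Z\times X$ to $X$. In particular, $B^\lambda$ is $2K$-regularizing from $X\times X$ to $X$.

In addition, $F(\Pi_\lambda\cdot,\cdot)$ is $K$-regularizing from $H^{-1/2}\times L^2$ to $L^2$, and $\Pi_\lambda G$ is $K$-regularizing from $L^2\times L^2$ to $H^{-1/2}$.
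\end{lemma}

\begin{proof}
With the notation $\eta=\xi-\xi'$, $a=|\xi|^2-|\xi'|^2$ and $n_t=\ReT(U(t)M)$, one has
\begin{align*}
\widehat{F_t(M,g)}(\xi)&=-\ii(2\pi)^{-\frac d2}\int\e^{\ii aW(t)}\,\widehat{n_t}(\eta)\,\widehat g(\xi')\,\dd\xi',\\
\widehat{G_t(f,g)}(\eta)&=\ii(2\pi)^{-\frac d2}|\eta|\e^{-\ii t|\eta|}\int\e^{-\ii aW(t)}\,\widehat f(\xi)\,\overline{\widehat g(\xi')}\,\dd\xi'.
\end{align*}
Note that $|\widehat{n_t}(\eta)|\le M^\sharp(\eta)=\frac12(|\widehat M(\eta)|+|\widehat M(-\eta)|)$ for all $t$. The cut-off restricts both expressions to $|\eta|\le\lambda$. After this restriction, let $F^1$ and $F^2$ be the parts of $F$ given by the regions $|\eta|\le4\jb{\xi'}$ and $|\eta|>4\jb{\xi'}$. Likewise, let $G^1$ and $G^2$ be the parts of $G$ given by the regions $|\xi|\le|\xi'|$ and $|\xi|>|\xi'|$. We prove that the following maps are $C/\eps$-regularizing:
\begin{align}
&F^1\colon H^{-1/2}\times H^k\to H^k,&& F^2\colon H^{k-1/2}\times L^2\to H^k,\label{listF}\\
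&G^1\colon L^2\times H^{l+1/2}\to H^l,&& G^2\colon H^{l+1/2}\times L^2\to H^l,\label{listG}\\
&F^2\colon H^{k-1}\times H^{1/2}\to H^k.\label{listE}
\end{align}
This implies the lemma. Indeed, one takes $b=(F^1,G^1)$, and $b'$ equal to $(F^2,G^2)$ with the arguments exchanged. For $F^2$, one uses \eqref{listF} in case (A1) and \eqref{listE} in case (A2). The last assertion of the lemma is the case $(k,l)=(0,-\frac12)$ of \eqref{listF} and \eqref{listG}.

The increments of $W$ after time $r$ are independent of $\cF_r$, so the arguments may be treated as deterministic in \eqref{reg}. Let $\mathcal N$ be the product of their norms. After multiplication by the weight of the target space, the Fourier transform of each of the five maps has the form
\[
\Theta_t(\zeta)=\int\e^{\pm\ii aW(t)}\gamma(t,\zeta,\xi')\,\dd\xi',\qquad|\gamma(t,\zeta,\xi')|\le\gamma_*(\zeta,\xi'),
\]
where $\zeta=\xi$ for $F$ and $\zeta=\eta$ for $G$, and where $\gamma$ is deterministic and continuous in $t$. Since $|\eta|\le\lambda$, the Young and Cauchy--Schwarz inequalities give $\|\int\gamma_*\,\dd\xi'\|_{L^2}\le C_\lambda\mathcal N$. This yields the required boundedness and continuity, and it justifies the use of Fubini's theorem below.

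Let $r\le t_1\le t_2$, and set $h_1=t_1-r$ and $h_2=t_2-t_1$. For real numbers $a_1,a_2$, the independence of the Brownian increments gives
\[
\bigl|\E_r\bigl[\e^{\ii a_2W(t_2)-\ii a_1W(t_1)}\bigr]\bigr|=\e^{-\eps^2(a_2-a_1)^2h_1/2}\,\e^{-\eps^2a_2^2h_2/2}.
\]
Expanding the square, one obtains
\[
\E_r\Bigl[\Bigl\|\int_s^t\Theta_\sigma\,\dd\sigma\Bigr\|_{L^2}^2\Bigr]\le2\int_s^t\int_{t_1}^t\Gamma(t_1-r,t_2-t_1)\,\dd t_2\,\dd t_1,
\]
where, with $a_1$ and $a_2$ the values of $a$ at $(\zeta,\xi_1')$ and $(\zeta,\xi_2')$,
\[
\Gamma(h_1,h_2)=\iiint\e^{-\eps^2(a_2-a_1)^2h_1/2}\,\e^{-\eps^2a_2^2h_2/2}\,\gamma_*(\zeta,\xi_1')\gamma_*(\zeta,\xi_2')\,\dd\xi_1'\,\dd\xi_2'\,\dd\zeta.
\]
It is thus sufficient to show that
\begin{equation}\label{Gamma}
\Gamma(h_1,h_2)\le\frac{C\mathcal N^2}{\eps^2\sqrt{h_1h_2}},\qquad h_1,h_2\in(0,1].
\end{equation}
For $q\in\Z$ and $h\in(0,1]$, set $\omega_h(q)=\sup_{|\alpha-q|\le1}\e^{-\eps^2\alpha^2h/2}$. A comparison with the Gaussian integral gives
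\begin{equation}\label{omega}
\sum_{q\in\Z}\omega_h(q)\le3+\frac{\sqrt{2\pi}}{\eps\sqrt h}\le\frac{6}{\eps\sqrt h}.
\end{equation}

\noindent$\bullet$ We first treat \eqref{listF} and \eqref{listG}. Set $\Theta^q(\zeta)=\int_{q\le a<q+1}\gamma_*(\zeta,\xi')\,\dd\xi'$. One has $\jb{\xi}\le C\jb{\xi'}$ in the region of $F^1$, and $\jb{\xi}\le C\jb{\eta}$ in the region of $F^2$. Moreover, since $l+\frac12\ge0$,
\[
\jb{\eta}^l|\eta|\le C\jb{\eta}^{\frac12}\max(\jb{\xi},\jb{\xi'})^{l+\frac12}.
\]
In each of the four cases, testing $\Theta^q$ against a function in $L^2$ therefore leads to the integral of Lemma~\ref{lem-shell}. Hence $\norm{\Theta^q}_{L^2}\le C\mathcal N$ for all $q$, and
\[
\Gamma(h_1,h_2)\le\sum_{q_1,q_2\in\Z}\omega_{h_1}(q_2-q_1)\,\omega_{h_2}(q_2)\norm{\Theta^{q_1}}_{L^2}\norm{\Theta^{q_2}}_{L^2}.
\]
The bound \eqref{Gamma} follows from \eqref{omega}.

\noindent$\bullet$ We now treat \eqref{listE}. In the region of $F^2$, one has $|\xi|\ge3\jb{\xi'}$. Thus $a\ge\frac12\jb{\xi}^2$, and $\jb{\xi}$ is comparable to $\jb{\eta}$. Consequently $\gamma_*\le C\jb{\xi}\chi(\eta)|\widehat g(\xi')|$, with $\chi=\jb{\cdot}^{k-1}M^\sharp$, and
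\[
\jb{\xi}^2\e^{-\eps^2a_2^2h_2/2}\le\jb{\xi}^2\e^{-\eps^2\jb{\xi}^4h_2/8}\le\frac{C}{\eps\sqrt{h_2}}.
\]
Set $\Xi_j=\chi\ast(|\widehat g|\mathbf 1_{A_j})$. Since $a_2-a_1=|\xi_1'|^2-|\xi_2'|^2$, one gets from \eqref{omega}
\[
\Gamma(h_1,h_2)\le\frac{C}{\eps\sqrt{h_2}}\sum_{j_1,j_2}\omega_{h_1}(j_1-j_2)\norm{\Xi_{j_1}}_{L^2}\norm{\Xi_{j_2}}_{L^2}\le\frac{C}{\eps^2\sqrt{h_1h_2}}\sum_j\norm{\Xi_j}_{L^2}^2.
\]
For $d\le3$, the measure of $A_j$ is at most $C(1+j)^{1/2}$. By Young's inequality,
\[
\sum_j\norm{\Xi_j}_{L^2}^2\le C\norm{\chi}_{L^2}^2\sum_{j\ge0}(1+j)^{\frac12}\norm{\widehat g}_{L^2(A_j)}^2\le C\norm{M}_{H^{k-1}}^2\norm{g}_{H^{1/2}}^2.
\]
This gives \eqref{Gamma}, and the proof of Lemma~\ref{lem-bil} is complete.
\end{proof}

\section{Properties of the time integrals}\label{sec-int}

In this section, we estimate the integral of a regularizing map whose arguments are adapted processes. We need seminorms which add up the squares of the increments over a partition, instead of taking their maximum.

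Let $I=[t_0,t_0+\delta]$ be a deterministic interval with $\delta\le1$. For $m\ge0$, let $\cD_m(I)$ be its partition into $2^m$ intervals $J=[J_-,J_+]$ of equal length. If $x$ is a continuous adapted process with values in a Hilbert space $X$, we set $\osc_Jx=\sup_{s,t\in J}\norm{x(t)-x(s)}_X$ and
\[
Q_m(x;I)=\Bigl(\sum_{J\in\cD_m(I)}\E_{t_0}\bigl[(\osc_Jx)^2\bigr]\Bigr)^{\frac12},\qquad[x]_{I,X}=\sup_{m\ge0}2^{\frac m6}Q_m(x;I).
\]
These are $\cF_{t_0}$-measurable random variables with values in $[0,\infty]$. The index $X$ is omitted when there is no ambiguity. Observe that, for a deterministic constant $L$,
\begin{equation}\label{holder}
\osc_Jx\le L|J|^{\frac23}\ \text{ for all intervals }J\subset I\qquad\Longrightarrow\qquad[x]_I\le L.
\end{equation}

\begin{lemma}\label{lem-sew}
There exists a numerical constant $c_0$ with the following property. Let $b$ be $K$-regularizing from $Z\times X$ to $Y$, and let $x$ and $w$ be continuous adapted processes with values in $Z$ and $X$. Assume that almost surely $\norm{x(t)}_Z\le R$ on $I$, where $R$ is deterministic. Set
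\[
y(t)=\int_{t_0}^tb_\sigma(x(\sigma),w(\sigma))\,\dd\sigma.
\]
If almost surely $\norm{w(t)}_X\le R'$ on $I$, where $R'$ is deterministic, then
\begin{equation}\label{sew1}
[y]_I\le c_0K\delta^{\frac12}\bigl(RR'+R'[x]_I+R[w]_I\bigr).
\end{equation}
If instead $[x]_J\le R$ almost surely for all $J\in\cD_m(I)$ and all $m\ge0$, then
\begin{equation}\label{sew2}
[y]_I\le c_0KR\,\delta^{\frac12}\bigl(\norm{w(t_0)}_X+[w]_I\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $\cD_m=\cD_m(I)$ and $h_m=2^{-m}\delta$. For $p\ge0$, let $x_p$ and $w_p$ be the step functions equal to $x(J_-)$ and $w(J_-)$ on $[J_-,J_+)$, for $J\in\cD_p$. They converge uniformly to $x$ and $w$. Hence $y=\sum_{p\ge0}y_p$, where
\[
y_0(t)=\int_{t_0}^tb_\sigma(x_0,w_0)\,\dd\sigma,\qquad y_p(t)=\int_{t_0}^t\bigl(b_\sigma(x_p,w_p)-b_\sigma(x_{p-1},w_{p-1})\bigr)\,\dd\sigma\quad(p\ge1).
\]
For $J\in\cD_p$ with $p\ge1$, let $J^*\in\cD_{p-1}$ be the interval containing $J$. On $J$, the integrand of $y_p$ equals
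\[
b_\sigma\bigl(x(J_-)-x(J^*_-),w(J^*_-)\bigr)+b_\sigma\bigl(x(J_-),w(J_-)-w(J^*_-)\bigr),
\]
and all the arguments are $\cF_{J_-}$-measurable. Set $\pi_I=R\norm{w(t_0)}_X$ and
\[
\pi_J=\norm{x(J_-)-x(J^*_-)}_Z\norm{w(J^*_-)}_X+R\norm{w(J_-)-w(J^*_-)}_X,\qquad P_p=\Bigl(\sum_{J\in\cD_p}\E_{t_0}[\pi_J^2]\Bigr)^{\frac12}.
\]

\noindent$\bullet$ We first prove that
\begin{equation}\label{sew0}
[y]_I\le CK\delta^{\frac12}\sum_{p\ge0}P_p.
\end{equation}
For a $Y$-valued process $\phi$, set $V_m(\phi)^2=\sum_{L\in\cD_m}\E_{t_0}[\norm{\phi(L_+)-\phi(L_-)}_Y^2]$. Let $m\ge p$ and $J\in\cD_p$. We apply \eqref{reg} with $r=J_-$ on each interval $L\in\cD_m$ contained in $J$, and we add up the results:
\[
\sum_{L\in\cD_m,\,L\subset J}\E_{J_-}\bigl[\norm{y_p(L_+)-y_p(L_-)}_Y^2\bigr]\le K^2\pi_J^2\,h_m^{\frac12}\int_J\frac{\dd\sigma}{\sqrt{\sigma-J_-}}=2K^2\pi_J^2(h_mh_p)^{\frac12}.
\]
Thus $V_m(y_p)\le\sqrt2K(h_mh_p)^{1/4}P_p$ for $m\ge p$. For $m<p$, the Cauchy--Schwarz inequality gives
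\[
V_m(y_p)\le2^{\frac{p-m}2}V_p(y_p)\le\sqrt2Kh_m^{\frac12}P_p.
\]
In both cases $V_m(y_p)\le\sqrt2K\delta^{1/2}2^{-m/4}P_p$. By Minkowski's inequality,
\[
V_m(y)\le\sqrt2K\delta^{\frac12}2^{-\frac m4}\sum_{p\ge0}P_p.
\]
Since $y$ is continuous, the dyadic expansion of the points of $J\in\cD_m$ yields
\[
\osc_Jy\le2\sum_{m'\ge m}\ \max_{L\in\cD_{m'},\,L\subset J}\norm{y(L_+)-y(L_-)}_Y.
\]
Therefore $Q_m(y;I)\le2\sum_{m'\ge m}V_{m'}(y)$, and \eqref{sew0} follows.

\noindent$\bullet$ We now estimate the quantities $P_p$. One has $P_0=R\norm{w(t_0)}_X$. For $p\ge1$, one has $\pi_J=0$ when $J$ is the left half of $J^*$. Hence, for $m\ge0$,
\[
P_{m+1}\le\Lambda_m+R\,2^{-\frac m6}[w]_I,\qquad\text{where}\quad\Lambda_m=\Bigl(\sum_{J\in\cD_m}\E_{t_0}\bigl[\norm{w(J_-)}_X^2(\osc_Jx)^2\bigr]\Bigr)^{\frac12}.
\]
If $\norm{w}_X\le R'$, then $\Lambda_m\le R'2^{-m/6}[x]_I$, and \eqref{sew0} gives \eqref{sew1}.

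For \eqref{sew2}, let $J\in\cD_m$, and for $p\le m$ let $J^p\in\cD_p$ be the interval containing $J$. Then
\[
w(J_-)=w(t_0)+\sum_{p=1}^m\bigl(w(J^p_-)-w(J^{p-1}_-)\bigr).
\]
The term of index $p$ depends on $J$ only through $L=J^p$, and it is $\cF_{L_-}$-measurable. It vanishes if $L$ is the left half of $L^*$, and otherwise its norm is at most $\osc_{L^*}w$. Moreover, the assumption on $x$ gives
\[
\sum_{J\in\cD_m,\,J\subset L}\E_{L_-}\bigl[(\osc_Jx)^2\bigr]=Q_{m-p}(x;L)^2\le2^{-\frac{m-p}3}R^2,\qquad L\in\cD_p.
\]
Using Minkowski's inequality and conditioning each term on $\cF_{L_-}$, one obtains
\[
\Lambda_m\le R\,2^{-\frac m6}\norm{w(t_0)}_X+R\sum_{p=1}^m2^{-\frac{m-p}6}Q_{p-1}(w;I)\le R\,2^{-\frac m6}\bigl(\norm{w(t_0)}_X+2m[w]_I\bigr).
\]
The right-hand side is summable in $m$, and \eqref{sew0} gives \eqref{sew2}.
\end{proof}

Two simple observations will be used together with Lemma~\ref{lem-sew}.

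First, the lemma applies to stopped solutions. Assume that $w(t)=w(0)+\int_0^t\phi(\sigma)\,\dd\sigma$ for $t\le\tau$, and that $\widetilde\phi=\phi$ on $[0,\tau]$. Then
\begin{equation}\label{stop}
\osc_Jw^\tau\le\osc_J\int_{t_0}^{\cdot}\widetilde\phi(\sigma)\,\dd\sigma\qquad\text{for all intervals }J\subset I.
\end{equation}
Below, $\widetilde\phi$ is always obtained from $\phi$ by stopping the arguments of the bilinear maps at time $\tau$.

Second, local bounds can be iterated. Assume that $[w]_I\le\norm{w(t_0)}+\nu$ almost surely on every interval $I=[t_0,t_0+\delta]$, where $\delta$ and $\nu$ are fixed constants. Since $\E_{t_0}[(\osc_Iw)^2]\le[w]_I^2$, one has $\E[\sup_I\norm{w}^2]\le6\,\E[\norm{w(t_0)}^2]+4\nu^2$. By recursion, for all $T>0$,
\begin{equation}\label{iter}
\E\Bigl[\sup_{0\le t\le T}\norm{w(t)}^2\Bigr]\le C(T,\delta)\bigl(\E[\norm{w(0)}^2]+\nu^2\bigr).
\end{equation}

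\section{Analysis of the Cauchy problem}\label{sec-cauchy}

In this section, we define approximate solutions of \eqref{prob} and prove bounds which are uniform in the approximation parameter. The central one is Proposition~\ref{prop-wave}. We then state the main theorem and derive its corollaries.

\subsection{Presentation of the regularized system}
For $\lambda\ge1$, we keep only the frequencies at most $\lambda$ of the wave in the coupling terms:
\[
\ii\,\dd u^\lambda+\Delta u^\lambda\circ\dd W=\ReT(\Pi_\lambda N^\lambda)u^\lambda\,\dd t,\qquad\ii\partial_tN^\lambda+|\nabla|N^\lambda=-|\nabla|\Pi_\lambda|u^\lambda|^2.
\]
This means that $u^\lambda=Sv^\lambda$ and $N^\lambda=UM^\lambda$, where $z^\lambda=(v^\lambda,M^\lambda)$ solves the random ordinary differential equation
\begin{equation}\label{approx}
z^\lambda(t)=z_0+\int_0^tB^\lambda_\sigma(z^\lambda(\sigma),z^\lambda(\sigma))\,\dd\sigma.
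\end{equation}
In the rest of the paper, $\mu=\norm{u_0}_{L^2}$.

\subsection{Properties of the regularized solution}\mbox{}

\textbf{Conservation of the $\mathbf L^{\mathbf 2}$-norm.}
The cut-off leaves the potential real-valued, so the conservation law of \eqref{prob} is kept.

\begin{proposition}\label{prop-mass}
Let $(k,l)$ be admissible, $z_0\in X^{k,l}$ and $\lambda\ge1$. Equation~\eqref{approx} has a unique global solution in $X^{k,l}$. This solution is adapted, and $\norm{v^\lambda(t)}_{L^2}=\mu$ for all $t\ge0$. On every bounded interval, it is bounded and Lipschitz continuous in $X^{k,l}$, with deterministic constants which may depend on $\lambda$.
\end{proposition}

\begin{proof}
The maps $B_t^\lambda$ are bilinear and uniformly bounded on $X^{k,l}$. Picard iteration thus gives a unique local solution, which is adapted. The potential $\ReT(\Pi_\lambda U(t)M^\lambda)$ is real and bounded, so the derivative of $\norm{v^\lambda}_{L^2}^2$ vanishes. It follows that $\norm{\partial_tM^\lambda}_{H^l}\le C_\lambda\mu^2$. Finally, $\norm{\partial_tv^\lambda}_{H^k}\le C_\lambda\norm{M^\lambda}_{H^l}\norm{v^\lambda}_{H^k}$, and Gronwall's lemma concludes the proof.
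\end{proof}

By uniqueness, $z^\lambda$ does not depend on the choice of $(k,l)$. Owing to \eqref{holder}, the seminorms $[\,\cdot\,]_I$ of the stopped regularized solutions are finite. They may therefore be absorbed in the estimates below.

\medskip
\textbf{Bounds for the wave component in $\mathbf H^{\mathbf{-1/2}}$.}
The next result is the a priori estimate which prevents collapse.

\begin{proposition}\label{prop-wave}
There exists $C_*\in(0,\infty)$, depending only on $d$, such that for all $z_0\in X^{0,-1/2}$, all $\lambda\ge1$ and all $R\ge\max(1,\mu,2\norm{N_0}_{H^{-1/2}})$, one has
\[
\PP\Bigl(\exists\,t\ge0:\ \norm{M^\lambda(t)}_{H^{-1/2}}>R\,\e^{C_*\eps^{-2}\mu^2t}\Bigr)\le\frac{2\mu^2}{R^2}.
\]
\end{proposition}

\begin{proof}
We drop the index $\lambda$. If $\mu=0$, then $M$ is constant, so we assume that $\mu>0$. The seminorms of $v$ are taken in $L^2$ and those of $M$ in $H^{-1/2}$. Let $K$ be given by Lemma~\ref{lem-bil} for $(k,l)=(0,-\frac12)$, and set $c=\max(1,c_0K)$. Note that $c\le C/\eps$. For $\rho\ge R$, define
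\[
\tau_\rho=\inf\{t\ge0:\norm{M(t)}_{H^{-1/2}}\ge\rho\},\qquad\delta=(8c\rho)^{-2}.
\]

\noindent$\bullet$ \emph{One step.} Let $I$ have length $\delta$ and write $\tau=\tau_\rho$. One has $\norm{v^\tau}_{L^2}=\mu\le\rho$ and $\norm{M^\tau}_{H^{-1/2}}\le\rho$. We apply \eqref{stop} and \eqref{sew1} to the two components of \eqref{approx}, using the last assertion of Lemma~\ref{lem-bil}:
\begin{align*}
[v^\tau]_I&\le c\delta^{\frac12}\bigl(\rho\mu+\mu[M^\tau]_I+\rho[v^\tau]_I\bigr)\le\frac18\bigl(\mu+[M^\tau]_I+[v^\tau]_I\bigr),\\
[M^\tau]_I&\le c\delta^{\frac12}\bigl(\mu^2+2\mu[v^\tau]_I\bigr)=\frac{\mu}{8\rho}\bigl(\mu+2[v^\tau]_I\bigr).
\end{align*}
Adding these inequalities and using $\mu\le\rho$ gives $[v^\tau]_I\le\mu/2$. The second inequality then yields
\begin{equation}\label{onestep}
\E_{I_-}\bigl[(\osc_IM^\tau)^2\bigr]\le[M^\tau]_I^2\le\Bigl(\frac{\mu^2}{4\rho}\Bigr)^2.
\end{equation}

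\noindent$\bullet$ \emph{A time interval whose length does not depend on $\rho$.} Let $\ell=\lfloor\rho^2/\mu^2\rfloor$, and let $I_1,\ldots,I_\ell$ be consecutive intervals of length $\delta$ starting at some time $t_0\ge0$. Since $\ell\ge\rho^2/(2\mu^2)$, they cover $[t_0,t_0+T_0]$, where
\[
T_0=\frac{1}{128c^2\mu^2}.
\]
Let $O_j=\osc_{I_j}M^\tau$, and let $\overline O_j$ be the conditional expectation of $O_j$ at the left endpoint of $I_j$. By \eqref{onestep}, one has $\sum_j\overline O_j\le\ell\mu^2/(4\rho)\le\rho/4$. The variables $O_j-\overline O_j$ are martingale differences, and the sum of their variances is at most $\ell\mu^4/(16\rho^2)\le\mu^2/16$. Chebyshev's inequality gives
\begin{equation}\label{double}
\PP\Bigl(\osc_{[t_0,t_0+T_0]}M^{\tau_\rho}\ge\frac\rho2\Bigr)\le\PP\Bigl(\sum_{j=1}^\ell(O_j-\overline O_j)\ge\frac\rho4\Bigr)\le\frac{\mu^2}{\rho^2}.
\end{equation}

\noindent$\bullet$ \emph{Iteration.} For $j\ge0$, let $\rho_j=2^jR$ and $\Omega_j=\{\tau_{\rho_j}\le(j+1)T_0\}$. Suppose that $j$ is the first index for which $\Omega_j$ occurs. Then $\norm{M}_{H^{-1/2}}\le\rho_j/2$ on $[0,jT_0]$, and this norm reaches $\rho_j$ during $[jT_0,(j+1)T_0]$. The event in \eqref{double} thus occurs with $\rho=\rho_j$ and $t_0=jT_0$. Therefore
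\[
\PP\Bigl(\bigcup_{j\ge0}\Omega_j\Bigr)\le\sum_{j\ge0}\frac{\mu^2}{4^jR^2}\le\frac{2\mu^2}{R^2}.
\]
Outside this union, one has $\norm{M(t)}_{H^{-1/2}}\le R\,2^{t/T_0}$ for all $t\ge0$. Since $1/T_0\le C\eps^{-2}\mu^2$, Proposition~\ref{prop-wave} is proved.
\end{proof}

\textbf{Bounds for the regularized solution in $\mathbf X^{\mathbf{k,l}}$.}
From now on, constants may depend on $\eps$, $k$ and $l$.

\begin{proposition}\label{prop-high}
Let $(k,l)$ be admissible and $X=X^{k,l}$. For all $T,\rho\in(0,\infty)$, one has
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_{\lambda\ge1}\ \sup_{\norm{z_0}_X\le\rho}\PP\Bigl(\sup_{0\le t\le T}\norm{z^\lambda(t)}_X\ge R\Bigr)=0.
\end{equation}
\end{proposition}

The proof uses the following estimate of temporal regularity.

\begin{lemma}\label{lem-time}
Let $(k,l)$ be admissible, $X=X^{k,l}$ and $R\ge1$. There exists $\delta_R\in(0,1]$, independent of $\lambda$, with the following property. If $z=z^\lambda$ and if $\tau$ is a stopping time such that $\norm{z^\tau(t)}_X\le R$ for all $t\ge0$, then almost surely $[z^\tau]_{I,X}\le R$ for every interval $I$ of length at most $\delta_R$.
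\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem-time}]
Lemma~\ref{lem-bil}, together with \eqref{stop} and \eqref{sew1}, gives
\[
[z^\tau]_{I,X}\le C|I|^{\frac12}\bigl(R^2+2R[z^\tau]_{I,X}\bigr).
\]
It suffices to choose $\delta_R$ such that $CR\,\delta_R^{1/2}\le1/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-high}]
For $X=X^{0,-1/2}$, the result follows from Propositions~\ref{prop-mass} and~\ref{prop-wave}. We show that \eqref{tight} holds for $X$ as soon as it holds for the reference space $Z$ of $X$. This covers first the case (A1), and then the case (A2).

Write $z=z^\lambda$, fix $R_1>\max(1,\rho)$, and let $\tau=\inf\{t\ge0:\norm{z(t)}_Z\ge R_1\}$. By Lemma~\ref{lem-time} in the space $Z$, one has $[z^\tau]_{J,Z}\le R_1$ on all intervals $J$ of length at most $\delta_{R_1}$. Let $I=[t_0,t_0+\delta]$ with $\delta\le\delta_{R_1}$. We apply \eqref{sew2} to the maps $b$ and $b'$ of Lemma~\ref{lem-bil}, with $x=z^\tau$ in $Z$ and $w=z^\tau$ in $X$. With \eqref{stop}, this gives an estimate which is linear in the higher norm:
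\[
[z^\tau]_{I,X}\le CR_1\delta^{\frac12}\bigl(\norm{z^\tau(t_0)}_X+[z^\tau]_{I,X}\bigr).
\]
If in addition $CR_1\delta^{1/2}\le1/2$, then $[z^\tau]_{I,X}\le\norm{z^\tau(t_0)}_X$. By \eqref{iter} and Markov's inequality,
\[
\PP\Bigl(\sup_{0\le t\le T}\norm{z(t)}_X\ge R\Bigr)\le\PP\Bigl(\sup_{0\le t\le T}\norm{z(t)}_Z\ge R_1\Bigr)+\frac{C(T,R_1)\rho^2}{R^2}.
\]
Letting $R\to\infty$, and then $R_1\to\infty$, concludes the proof.
\end{proof}

\subsection{Well-posedness results}

We can now state the main theorem.

\begin{theorem}\label{th-main}
Let $d\in\{1,2,3\}$, $\kappa\in\R$ and $\eps\in(0,1]$. Let $(k,l)$ be admissible, let $X=X^{k,l}$, and let $(u_0,N_0)\in X$.
\begin{enumerate}
\item[(i)] There exists an adapted process $(u,N)$, with paths in $\mathcal C([0,\infty),X)$, such that for all $T\in(0,\infty)$, $(u^\lambda,N^\lambda)$ converges to $(u,N)$ in probability in $\mathcal C([0,T],X)$ as $\lambda\to\infty$. The map $(u_0,N_0)\mapsto(u,N)$ is continuous on $X$ for the same mode of convergence.
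\item[(ii)] Almost surely, $\norm{u(t)}_{L^2}=\norm{u_0}_{L^2}=\mu$ for all $t\ge0$. Moreover, for all $R\ge\max(1,\mu,2\norm{N_0}_{H^{-1/2}})$, one has
\begin{equation}\label{growth}
\PP\Bigl(\norm{N(t)}_{H^{-1/2}}\le R\,\e^{C_*\eps^{-2}\mu^2t}\ \text{ for all }t\ge0\Bigr)\ge1-\frac{2\mu^2}{R^2}.
\end{equation}
\item[(iii)] If $k\ge1$, in particular if $X=H^1\times L^2$, then $(u,N)$ is a mild solution of \eqref{prob} on $[0,\infty)$. Any mild solution up to a stopping time, with the same initial value, almost surely coincides with $(u,N)$ up to that time.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec-proof}. The process $(u,N)$ does not depend on $(k,l)$, since the regularized solutions do not. For $k<1$, we call it the solution of \eqref{prob}. By (i) and (iii), this is the only definition which extends continuously the solution map on smooth initial values.

\begin{remark}
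The exceptional null set in Theorem~\ref{th-main} may depend on the initial value, and we do not construct a pathwise flow. The method is limited to $d\le3$: for $d\ge4$, the measure of the set of admissible $\xi^\perp$ in the proof of Lemma~\ref{lem-shell} is not bounded.
\end{remark}

The theorem has the following consequences.

\begin{corollary}\label{cor-smooth}
Let $k\ge1$ and $(u_0,N_0)\in H^k\times H^{k-1}$. Almost surely, the mild solution of \eqref{prob} belongs to $\mathcal C([0,\infty),H^k\times H^{k-1})$, and
\[
\sup_{t\ge0}\ \e^{-C_*\eps^{-2}\mu^2t}\norm{N(t)}_{H^{-1/2}}<\infty.
\]
If $u_0$ and $N_0$ belong to all Sobolev spaces, then almost surely so do $u(t)$ and $N(t)$, for all $t\ge0$.
\end{corollary}

\begin{proof}
The pair $(k,k-1)$ is of type (A2). Apply Theorem~\ref{th-main}, and let $R\to\infty$ in \eqref{growth}. For the last assertion, let $k$ run through $\N$.
\end{proof}

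\begin{corollary}\label{cor-rate}
Let $(k,l)$ be admissible, $\theta>0$ and $(u_0,N_0)\in X^{k+\theta,l+\theta}$. The regularized solutions converge with order $\theta$ in probability: for all $T\in(0,\infty)$,
\[
\lim_{A\to\infty}\ \sup_{\lambda\ge1}\ \PP\Bigl(\sup_{0\le t\le T}\norm{(u^\lambda,N^\lambda)(t)-(u,N)(t)}_{X^{k,l}}>A\lambda^{-\theta}\Bigr)=0.
\]
\end{corollary}

\begin{proof}
We use the estimate \eqref{stabP}, proved in the next section, with $\widetilde z_0=z_0$ and $\alpha=A\lambda^{-\theta}$. Letting $\widetilde\lambda\to\infty$ shows that the probability above is at most $2\varpi(R)+C(T,R)A^{-2}$. It remains to let $A\to\infty$, and then $R\to\infty$.
\end{proof}

\section{Stability analysis: proof of Theorem~\ref{th-main}}\label{sec-proof}

We begin with a comparison between two regularized solutions, which may differ both in their initial values and in their cut-offs.

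\begin{lemma}\label{lem-stab}
Let $(k,l)$ be admissible, $\theta\ge0$, $X=X^{k,l}$ and $X_\theta=X^{k+\theta,l+\theta}$. Let $T>0$, $R\ge1$ and $1\le\lambda\le\widetilde\lambda$. Let $z$ and $\widetilde z$ be the solutions of \eqref{approx} with parameters $\lambda$ and $\widetilde\lambda$, and with initial values $z_0$ and $\widetilde z_0$ whose norms in $X_\theta$ are less than $R$. Set
\[
\tau=\inf\bigl\{t\ge0:\max(\norm{z(t)}_{X_\theta},\norm{\widetilde z(t)}_{X_\theta})\ge R\bigr\}.
\]
Then, with a constant independent of $\lambda$, $\widetilde\lambda$, $z_0$ and $\widetilde z_0$, one has
\[
\E\Bigl[\sup_{0\le t\le T\wedge\tau}\norm{z(t)-\widetilde z(t)}_X^2\Bigr]\le C(T,R)\bigl(\norm{z_0-\widetilde z_0}_X^2+\lambda^{-2\theta}\mathbf 1_{\lambda\ne\widetilde\lambda}\bigr).
\]
\end{lemma}

\begin{proof}
The difference $w=z-\widetilde z$ satisfies
\[
\partial_tw=B^\lambda_t(z,w)+B^\lambda_t(w,\widetilde z)-D_t(\widetilde z,\widetilde z),\qquad D=B^{\widetilde\lambda}-B^\lambda.
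\]
For $x=(f,M)$ and $y=(g,M')$, one has
\[
D_t(x,y)=\bigl(F_t(\Pi_{\widetilde\lambda}(1-\Pi_\lambda)M,g),\ (1-\Pi_\lambda)\Pi_{\widetilde\lambda}G_t(f,g)\bigr).
\]
The operator $1-\Pi_\lambda$ maps $H^{l+\theta}$ to $H^l$ with norm at most $\lambda^{-\theta}$. We apply Lemma~\ref{lem-bil} in $X$ to the first component of $D$, and in $X_\theta$ to the second one. This shows that $D$ is $C\lambda^{-\theta}$-regularizing from $X_\theta\times X_\theta$ to $X$. Of course, $D=0$ if $\lambda=\widetilde\lambda$.

By Lemma~\ref{lem-time} in the space $X_\theta$, the seminorms of $z^\tau$ and $\widetilde z^\tau$ in $X_\theta$, and hence in $X$, are at most $R$ on all intervals of length at most $\delta_R$. Let $I=[t_0,t_0+\delta]$ with $\delta\le\delta_R$. We estimate the first two terms of the equation for $w$ by \eqref{sew2}, exchanging the arguments in the second one, and the last term by \eqref{sew1}. With \eqref{stop}, this gives
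\[
[w^\tau]_{I,X}\le CR\,\delta^{\frac12}\bigl(\norm{w^\tau(t_0)}_X+[w^\tau]_{I,X}\bigr)+CR^2\lambda^{-\theta}\mathbf 1_{\lambda\ne\widetilde\lambda}.
\]
We choose $\delta$ such that $CR\,\delta^{1/2}\le1/2$, absorb $[w^\tau]_{I,X}$ in the left-hand side, and apply \eqref{iter}.
\end{proof}

Assume in Lemma~\ref{lem-stab} that the initial values have norms at most $\rho<R$ in $X_\theta$. Let $\varpi(R)$ be the double supremum in \eqref{tight} for the space $X_\theta$, so that $\varpi(R)\to0$ as $R\to\infty$. Since $\PP(\tau\le T)\le2\varpi(R)$, Markov's inequality gives, for all $\alpha>0$,
\begin{equation}\label{stabP}
\PP\Bigl(\sup_{0\le t\le T}\norm{z(t)-\widetilde z(t)}_X>\alpha\Bigr)\le2\varpi(R)+\frac{C(T,R)}{\alpha^2}\bigl(\norm{z_0-\widetilde z_0}_X^2+\lambda^{-2\theta}\mathbf 1_{\lambda\ne\widetilde\lambda}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th-main}]
The operators $S(t)$ and $U(t)$ are isometries and are strongly continuous in $t$. It is therefore enough to prove the statements for the unknown $z$.

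\noindent$\bullet$ \emph{Convergence and continuous dependence.} Fix $T>0$. On random variables with values in $\mathcal C([0,T],X)$, convergence in probability is given by the complete metric
\[
\mathrm{dist}(z,\widetilde z)=\E\Bigl[\min\Bigl(1,\sup_{0\le t\le T}\norm{z(t)-\widetilde z(t)}_X\Bigr)\Bigr].
\]
By \eqref{stabP} with $\theta=0$ and $\lambda=\widetilde\lambda$, the maps $z_0\mapsto z^\lambda$, $\lambda\ge1$, are uniformly equicontinuous on the bounded subsets of $X$ for this metric. By \eqref{stabP} with $\theta=1$ and $z_0=\widetilde z_0$, the family $z^\lambda$ is Cauchy as $\lambda\to\infty$ whenever $z_0\in X^{k+1,l+1}$. This space is dense in $X$. Hence $z^\lambda$ converges for every $z_0\in X$, and its limit $z$ depends continuously on $z_0$.

As $T$ is arbitrary, $z$ is defined on $[0,\infty)$. There is a sequence $\lambda_j\to\infty$ along which the convergence is almost sure, uniformly on bounded intervals. In particular, $z$ is continuous and adapted. This proves (i).

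\noindent$\bullet$ \emph{Conservation and growth.} The identity $\norm{v^\lambda(t)}_{L^2}=\mu$ passes to the limit along the sequence $\lambda_j$. If the bound in \eqref{growth} fails for $z$ at some time, then it fails at that time for $z^{\lambda_j}$, for all large $j$. Proposition~\ref{prop-wave} and Fatou's lemma thus give \eqref{growth}. This proves (ii).

\noindent$\bullet$ \emph{The equation.} Let $k\ge1$. Then $l\ge0$, so $z^{\lambda_j}\to z$ in $X^{1,0}$, uniformly on bounded intervals. Recall that the maps $B^\lambda_t$ satisfy \eqref{crude} uniformly and converge pointwise to $B_t$. By dominated convergence in $X^{-1/2,-1/2}$, equation \eqref{approx} gives \eqref{mild} in the limit.

\noindent$\bullet$ \emph{Uniqueness.} Let $\widetilde z$ be a mild solution up to a stopping time $\widetilde\tau$, with initial value $z_0$. Fix $R>\max(1,\norm{z_0}_{X^{1,0}})$. Let $\tau$ be the minimum of $\widetilde\tau$ and of the first time at which $z$ or $\widetilde z$ has norm $R$ in $X^{1,0}$. By \eqref{crude}, the processes $z^\tau$ and $\widetilde z^\tau$ are Lipschitz continuous in $X^{-1/2,-1/2}$ with constant $CR^2$. We use the interpolation inequality
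\[
\norm{f}_{L^2}\le\norm{f}_{H^{-1/2}}^{\frac23}\norm{f}_{H^1}^{\frac13}
\]
for their first components. It shows that their oscillations in $Z=X^{0,-1/2}$ on any interval $J$ with $|J|\le1$ are at most $L|J|^{2/3}$, where $L=CR^2\ge R$. By \eqref{holder}, one has $[z^\tau]_{J,Z}\le L$ and $[\widetilde z^\tau]_{J,Z}\le L$.

Let $w=z^\tau-\widetilde z^\tau$ and $I=[t_0,t_0+\delta]$, with $\delta\le1$. Then $[w]_{I,Z}\le2L$. For $\lambda\in\N$ with $\lambda\ge1$, set
\[
y^\lambda(t)=\int_{t_0}^t\bigl(B^\lambda_\sigma(z^\tau,w)+B^\lambda_\sigma(w,\widetilde z^\tau)\bigr)\,\dd\sigma.
\]
Lemma~\ref{lem-bil} and \eqref{sew2} give $[y^\lambda]_{I,Z}\le CL\delta^{1/2}(\norm{w(t_0)}_Z+[w]_{I,Z})$, uniformly in $\lambda$. Let $J\subset I$ be an interval. If $\tau<J_-$, then $w$ is constant on $J$. Otherwise, for $s,t\in J$, equation \eqref{mild} yields
\[
w(t)-w(s)=\lim_{\lambda\to\infty}\bigl(y^\lambda(t\wedge\tau)-y^\lambda(s\wedge\tau)\bigr)\quad\text{in }X^{-1/2,-1/2}.
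\]
The norm of $Z$ is lower semicontinuous for this convergence, so that $\osc_Jw\le\liminf_\lambda\osc_Jy^\lambda$. By the conditional Fatou lemma,
\[
[w]_{I,Z}\le CL\delta^{\frac12}\bigl(\norm{w(t_0)}_Z+[w]_{I,Z}\bigr).
\]
We choose $\delta$ such that $CL\delta^{1/2}\le1/2$. Since $w(0)=0$, the estimate \eqref{iter} with $\nu=0$ shows that $w=0$ almost surely. Letting $R\to\infty$ gives $z=\widetilde z$ up to time $\widetilde\tau$. This proves (iii) and completes the proof of Theorem~\ref{th-main}.
\end{proof}

\end{document}
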